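\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{\bf Subcritical and critical multiplicative chaos for Dyson's Brownian motion at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the characteristic polynomial of the stationary circular Dyson Brownian motion as a random field in space and time. For every $\beta>0$, we prove that the normalized powers of its modulus converge to the Liouville measure of the Gaussian free field on a cylinder, in the whole subcritical phase and at the critical point. The same holds for exponentials of the counting function. Bourgade and Falconet obtained the subcritical case for $\beta=2$ and predicted that it extends to all temperatures. We deduce the leading order of the space-time maximum and the optimal rigidity of the trajectories. The proof builds on the method of Lambert, Ostrovsky and Simm for asymptotically Gaussian fields. The regularization is removed by a coupling argument which needs no determinantal structure and allows the particles to collide.
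\end{abstract}

\section{Introduction}
\subsection{Background and results for the circular Dyson Brownian motion}

Since the work of Hughes, Keating and O'Connell \cite{HKO}, the logarithm of the characteristic polynomial of a Haar unitary matrix has been known to behave like a log-correlated Gaussian field. Its exponential should then be described by Kahane's Gaussian multiplicative chaos (GMC) \cite{Kah}. Webb \cite{Webb} confirmed this in the $L^2$-phase. Lambert, Ostrovsky and Simm \cite{LOS} reached the whole subcritical phase for regularized counting statistics, by observing that Berestycki's truncation of the thick points \cite{Ber} applies to any field which is close enough to Gaussian. The subcritical theory without regularization was completed in \cite{NSW}. For the circular $\beta$-ensemble (C$\beta$E) we refer to \cite{Lam,LN}, and to \cite{LNPZ} for recent work at criticality.

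These results concern measures on the circle $\T=\R/2\pi\Z$. A two-dimensional field appears when the eigenvalues move. For $\beta>0$, the circular Dyson Brownian motion is the solution of
\begin{equation}\label{DBM}
d\theta_j=\frac1N\sum_{k\ne j}\cot\frac{\theta_j-\theta_k}{2}\,dt+\frac{2}{\sqrt{\beta N}}\,dB_j,\qquad 1\le j\le N,
\end{equation}
where the $B_j$ are independent Brownian motions. We run it at equilibrium, so that at each time the points $e^{i\theta_j}$ form a C$\beta$E. For $\beta=2$ these are the eigenvalues of a Brownian motion on the unitary group. For $\Im z\ge0$, let
\[
X_N(t,z)=\sum_{j=1}^N\log\big(1-e^{i(z-\theta_j(t))}\big),\qquad h_N=\sqrt\beta\,\Re(wX_N),
\]
where $w\in\{1,i,-i\}$ is fixed throughout. For real $x$, $\Re X_N(t,x)$ is the logarithm of the modulus of the characteristic polynomial at $e^{ix}$, and $-\pi^{-1}\Im X_N(t,x)$ is a centered counting function. We study the random measures
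\[
\mu_N^\gamma(dt\,dx)=\frac{e^{\gamma h_N(t,x)}}{m_N(\gamma)}\,dt\,dx,\qquad m_N(\gamma)=\E\, e^{\gamma h_N(t,x)},
\]
on the cylinder $\R\times\T$.

The Gaussian fluctuations of \eqref{DBM} were identified by Spohn \cite{Spo}. Let $(g_k)_{k\ge1}$ be independent stationary complex Ornstein--Uhlenbeck processes with $\E[g_k(t)\overline{g_k(t')}]=e^{-k|t-t'|}$, and set
\[
\Xi(t,z)=\sum_{k\ge1}\sqrt{2/k}\;g_k(t)e^{ikz},\qquad G=\Re(w\Xi).
\]
For real $x,x'$, in the sense of distributions,
\begin{equation}\label{cov}
\E[G(t,x)G(t',x')]=-\log\big|1-e^{-|t-t'|+i(x-x')}\big|.
\end{equation}
Thus $G$ is the Gaussian free field on the cylinder with its circle averages removed. For $0<\gamma<2$, let $\nu^\gamma$ be its GMC measure, also called the Liouville measure. Let $\nu^2$ be the critical measure in the Seneta--Heyde normalization. Both are defined in Appendix~\ref{app}.

Bourgade and Falconet \cite{BF} proved that $\mu_N^\gamma$ converges in law to $\nu^\gamma$ for $\beta=2$ and $0<\gamma<2$. Their proof goes through multi-time Fisher--Hartwig asymptotics and uses that the process is determinantal. See \cite{Kel} for non-intersecting Brownian motions on the line, and \cite{CiL} for planar chaos measures coming from non-Hermitian matrices. In their introduction, Bourgade and Falconet predict that the convergence persists at arbitrary temperature. In our notation, this reads as follows.

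\begin{conjecture}[Bourgade and Falconet \cite{BF}]\label{conj}
For every $\beta>0$ and $0<\gamma<2$, the measure $\mu^\gamma_N$ converges in law to $\nu^\gamma$.
\end{conjecture}

Our first result proves this conjecture, with a polynomial rate.

\begin{theorem}\label{th:sub}
Let $\beta>0$. For each $N$, there is a coupling of \eqref{DBM} with $(g_k)$ such that the following holds. For every $0<\gamma<2$ there is $c>0$ such that, for every compactly supported Lipschitz function $f$ on $\R\times\T$,
\[
\E\big|\mu_N^\gamma(f)-\nu^\gamma(f)\big|=O(N^{-c}).
\]
\end{theorem}

The method also covers the critical point. To our knowledge, this case is new even for the unitary Brownian motion.

\begin{theorem}\label{th:crit}
For every $\beta>0$, the measure $\sqrt{\log N}\,\mu_N^2$ converges in law to $\nu^2$ for the vague topology.
\end{theorem}

\begin{remark}
The chaos of $G$ on a single time slice degenerates at $\gamma=\sqrt2$. For $\gamma>\sqrt2$, the mass of $\nu^\gamma$ therefore comes from exceptional times, which limit theorems at a fixed time do not detect. We do not treat negative powers of the characteristic polynomial or initial data far from equilibrium.
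\end{remark}

As pointed out in \cite{LOS}, convergence in the whole subcritical phase forces the field to take large values. Here the resulting lower bound is sharp.

\begin{theorem}\label{th:max}
Let $\beta>0$, let $I\subset\R$ be a compact interval and $J\subset\T$ an arc, both of positive length. Then, in probability,
\[
\frac{\sup_{I\times J}h_N}{\log N}\to2,\qquad
\frac{N}{\log N}\,\sup_{t\in I}\max_j\Big|\theta_j(t)-\frac{2\pi j}{N}-\bar\theta(t)+\pi\Big|\to\frac{4}{\sqrt\beta},
\]
where $\bar\theta=N^{-1}\sum_j\theta_j$ and the particles are labeled in increasing order.
\end{theorem}

At a fixed time, the first constant is $\sqrt2$ instead of $2$, and much finer results are known \cite{CMN}. For $\beta=2$, the space-time maximum is discussed in \cite{BF}.

\subsection{Strategy of the proof}

The approach of \cite{LOS} has two ingredients: a strong Gaussian approximation down to almost microscopic scales, and a second moment estimate away from the points which are too thick. It applies to a regularized field. Our main observation is that, for a Markov dynamics, the same second moment estimate also removes the regularization. Indeed, the microscopic part of the field depends essentially only on the recent noise, so its contributions at distant times are orthogonal.

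Let $(\F_t)$ be a filtration for which the processes driving the $g_k$ are Brownian motions. For $\tau>0$, let
\[
G_\tau(t,x)=G(t-\tau,x+i\tau),\qquad M_\tau=\exp\Big(\gamma G_\tau-\frac{\gamma^2}{2}\E G_\tau^2\Big).
\]
The field $G_\tau(t,\cdot)$ is the conditional expectation of $G(t,\cdot)$ given $\F_{t-\tau}$.

\begin{theorem}\label{th:general}
Let $f$ be continuous with compact support. For $0<\tau\le 1/5$, let $V_\tau(t,x)\ge0$ be a jointly measurable field, adapted to $(\F_t)$, such that
\[
\E[V_\tau(t,x)\,|\,\F_{t-\tau}]=1,\qquad \E[V_\tau(t,x)^2\,|\,\F_{t-\tau}]\le\Lambda_\tau
\]
for a deterministic $\Lambda_\tau$.
\begin{itemize}
\item[(a)] For $0<\gamma<2$, there are $\kappa,c>0$ depending only on $\gamma$ such that, if $\Lambda_\tau\le\tau^{-\kappa}$, then $\E\big|\int fM_\tau V_\tau-\nu^\gamma(f)\big|=O(\tau^c)$.
\item[(b)] If $\gamma=2$ and $\Lambda_\tau\le(\log\tau^{-1})^A$ for some fixed $A>0$, then $\sqrt{\log\tau^{-1}}\int fM_\tau V_\tau$ converges in law to $\nu^2(f)$ as $\tau\to0$.
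\end{itemize}
\end{theorem}

No assumption is made on the spatial correlations of $V_\tau$. To apply this theorem, we need to factorize $e^{\gamma h_N}$, which is done by the next two propositions. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-A})$ for every $A$, uniformly in the parameters. We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le(\log N)^Cb$ for a constant $C$. We set
\[
K=(\log N)^3 .
\]
By stationarity, we may start \eqref{DBM} at time $t_0=-(\log N)^2$.

\begin{proposition}[Strong Gaussian approximation]\label{pr:gauss}
One can construct $(g_k)$ and $(\F_t)$ as above in such a way that $\theta(t_0)$ is $\F_{t_0}$-measurable, the $B_j$ are $(\F_t)$-Brownian motions after $t_0$, and the following holds. For $|t|\le|t_0|/2$, $x\in\T$ and $K^2\le y\le N$, w.o.p.
\[
\sqrt\beta\,X_N(t,x+iy/N)-\Xi(t,x+iy/N)\prec y^{-1/2}.
\]
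\end{proposition}

\begin{proposition}[Restarting from a lattice]\label{pr:restart}
Let $K^{16}\le T\le\sqrt N$, $\tau=T/N$, $\epsilon=T^{-1/32}$ and $|t|\le|t_0|/2$. Let $X_N^0(t,\cdot)$ be the field at time $t$ of the solution of \eqref{DBM} which starts from $(2\pi j/N)_{j}$ at time $t-\tau$ and is driven by the same $B_j$. For every $x\in\T$, there is an $\F_{t-\tau}$-measurable angle $\omega=\omega(t,x)$ such that, w.o.p., for all $z=x+(v+i\epsilon)/N$ with $0\le v\le2\pi$,
\[
X_N(t,z)=X_N(t-\tau,x+i\tau)+X_N^0(t,z-\omega)+O_\prec(T^{-1/32}).
\]
\end{proposition}

Note that $z$ lies at a distance from the real axis which is much smaller than the particle spacing.

Coupling two Dyson Brownian motions through their noise is an idea of Bourgade, Erd\H{o}s, Yau and Yin \cite{BEYY}. It was developed in \cite{LSY,Bou} and applied to characteristic polynomials in \cite{BLZ}. Our use of characteristics and of Poisson kernels transported along them follows \cite{HL,Bou}. What we add is a weighted energy estimate for the difference of two solutions, in which all singular terms either cancel or are absorbed by the dissipation. It needs no lower bound on the gaps, and so it also covers $\beta<1$, where collisions occur.

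\subsection{Overview of the paper}

Section~\ref{sec:facts} collects two classical facts. In Section~\ref{sec:main}, we prove Theorem~\ref{th:general} and then deduce Theorems~\ref{th:sub}, \ref{th:crit} and~\ref{th:max}. The estimates on the dynamics, including Propositions~\ref{pr:gauss} and~\ref{pr:restart}, are proved in Section~\ref{sec:asymp}. Appendix~\ref{app} concerns the Gaussian measures $\nu^\gamma$.

We write $a\ll b$ if $a\le Cb$, and $a\asymp b$ if $a\ll b\ll a$. The constant may depend on fixed data such as $\beta$, $\gamma$ and $f$.

\subsection{The dynamics and its invariant measure}\label{sec:facts}

C\'epa and L\'epingle \cite{CL} proved that, for every $\beta>0$ and every initial condition, \eqref{DBM} has a unique strong solution with $\theta_1\le\dots\le\theta_N\le\theta_1+2\pi$, and that each term of the drift is locally integrable in time. In particular, the collision times have Lebesgue measure zero. The C$\beta$E, whose density is proportional to $\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta$, is invariant. Indeed, the generator preserves the finite-dimensional spaces of symmetric trigonometric polynomials of bounded degree, and their images have mean zero by integration by parts.

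The Morris integral (see \cite{For,BNR}) gives, for $a\ge0$ and $b,x\in\R$,
\[
\E\,e^{a\Re X_N(t,x)+b\Im X_N(t,x)}=\prod_{j=0}^{N-1}\frac{\Gamma(1+\beta j/2)\,\Gamma(1+a+\beta j/2)}{|\Gamma(1+\beta j/2+(a+ib)/2)|^2}.
\]
By Stirling's formula, the logarithm of the $j$-th factor is $(a^2+b^2)/(2\beta j)+O(j^{-2})$. Moreover, $h_N(t,\cdot)$ is the Poisson integral of its boundary values, and its law is invariant under rotations. Using Jensen's inequality, we conclude that for every $\gamma>0$ and $\Im z\ge0$,
\begin{equation}\label{moments}
\E\,e^{\gamma h_N(t,z)}\le m_N(\gamma)\asymp N^{\gamma^2/2}.
\end{equation}

\section{Proof of the main results}\label{sec:main}

\subsection{The subcritical phase}

We start with three estimates which hold for all $\gamma$. Let $d$ be the distance between $x,x'\in\T$. For $\tau\le\eta\le1$,
\begin{equation}\label{cov2}
\E[G_\tau(t,x)G_\eta(t,x')]=-\log\big|1-e^{-2\eta+i(x-x')}\big|=-\log(d+\eta)+O(1).
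\end{equation}
The increment $G_\tau(t,x)-G_\eta(t,x)$ is independent of $\F_{t-\eta}$. If $\tau\le\eta\ll d+\tau$, its covariance with $G_\tau(t,x')$ is $O(1)$ by \eqref{cov2}. Hence, for such $\eta$ and any $R>0$,
\begin{equation}\label{twopoint}
\E\big[M_\tau(t,x)M_\tau(t,x')\1_{M_\eta(t,x)\le R}\big]\le R\,\E\Big[\frac{M_\tau(t,x)}{M_\eta(t,x)}M_\tau(t,x')\Big]\ll R.
\end{equation}

Next, let $\A(t,x)\in\F_{t-\tau}$ be a jointly measurable family of events. Since $\E[|V_\tau-1|\,|\,\F_{t-\tau}]\le2$,
\begin{equation}\label{first}
\E\Big|\int fM_\tau\1_\A(V_\tau-1)\Big|\ll\sup_{t,x}\E[M_\tau\1_\A].
\end{equation}
The variable $D(t)=\int_\T fM_\tau\1_\A(V_\tau-1)\,dx$ is $\F_t$-measurable and centered given $\F_{t-\tau}$. Thus $\E[D(t)D(t')]=0$ when $|t-t'|\ge\tau$. By the conditional Cauchy--Schwarz inequality,
\begin{equation}\label{second}
\E\Big|\int fM_\tau\1_\A(V_\tau-1)\Big|^2\le2\tau\int\E D(t)^2dt
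\ll\tau\Lambda_\tau\sup_t\iint_{\T^2}\E\big[M_\tau(t,x)M_\tau(t,x')\1_{\A(t,x)}\big]dx\,dx'.
\end{equation}

We index the scales by their variance. Let $n=\E G_\tau^2=\log\tau^{-1}+O(1)$ and $\mathcal K=\{1,\dots,\lfloor n\rfloor\}\cup\{n\}$. For $k\in\mathcal K$, define $\eta_k$ by $\E G_{\eta_k}^2=k$. Then $\eta_k\asymp e^{-k}$ and $\eta_n=\tau$. For every $d\in[0,\pi]$, some $k\in\mathcal K$ satisfies $\eta_k\asymp d+\tau$.

\begin{proof}[Proof of Theorem~\ref{th:general}(a)]
Choose $a\in(1,2)$ and $p>0$ with $(1+p)\gamma^2/2<a$. Let $\kappa=(2-a)/4$ and
\[
\A(t,x)=\{M_{\eta_k}(t,x)\le\tau^{-\kappa}e^{ak}\text{ for all }k\in\mathcal K\}.
\]
Since $\E[M_\tau\,|\,\F_{t-\eta_k}]=M_{\eta_k}$, Markov's inequality gives
\[
\E[M_\tau\1_{\A^c}]\le\sum_{k\in\mathcal K}\tau^{\kappa p}e^{-apk}\,\E M_{\eta_k}^{1+p}=\tau^{\kappa p}\sum_{k\in\mathcal K}e^{pk((1+p)\gamma^2/2-a)}\ll\tau^{\kappa p}.
\]
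By \eqref{twopoint}, the integrand in \eqref{second} is $\ll\tau^{-\kappa}(d+\tau)^{-a}$. So \eqref{second} is $\ll\tau^{2-a-2\kappa}=\tau^{2\kappa}$. Applying \eqref{first} to $\A^c$, we obtain, for some $c>0$,
\begin{equation}\label{avg}
\E\Big|\int fM_\tau(V_\tau-1)\Big|\ll\tau^c.
\end{equation}

For $\tau/2\le\tau'\le\tau$, the field $M_{\tau'}/M_\tau$ satisfies the assumptions on $V_\tau$ with $\Lambda_\tau\ll1$. Summing \eqref{avg} over dyadic scales shows that $\int fM_\tau$ converges in $L^1(\mathbb P)$ at rate $\tau^c$. By Lemma~\ref{le:ident}, the limit is $\nu^\gamma(f)$. Together with \eqref{avg}, this proves the claim.
\end{proof}

\subsection{The critical case}

The barrier that we use now is the usual one in critical chaos \cite{DRSV}.

\begin{proof}[Proof of Theorem~\ref{th:general}(b)]
By Lemma~\ref{le:crit}, it is enough to show that $\sqrt n\int fM_\tau(V_\tau-1)\to0$ in probability. Let $R_k=G_{\eta_k}(t,x)-2k$, so that $M_{\eta_k}=e^{2R_k+2k}$. With $A'=2A+7$, define
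\[
\A=\{R_k\le\log n\text{ for all }k\in\mathcal K\},\qquad \A'=\{R_n\le-A'\log n\}.
\]
We split the integral according to $\A^c$, $\A\setminus\A'$ and $\A\cap\A'$.

The field $G_\eta$ is stationary and $\E(G_\eta(p)-G_\eta(q))^2\ll|p-q|/\eta$. Let $Q$ be a square of side $\eta=\eta_k$ with center $q$. Tilting the measure by $e^{2G_\eta(q)}$ adds a non-positive function to $G_\eta-G_\eta(q)$. The inequalities of Dudley and Borell therefore give $\E\exp(2\sup_QG_\eta)\ll e^{2k}$. The support of $f$ is covered by $O(e^{2k})$ such squares. Hence the probability that $\A$ fails somewhere on this support is
\[
\ll\sum_{k\in\mathcal K}e^{2k}\,e^{2k}\,e^{-4k}n^{-2}\ll n^{-1}.
\]
So the first part vanishes with probability tending to one.

Under $M_\tau(t,x)\cdot\mathbb P$, the process $(R_k)$ is a standard Brownian motion observed at the times $k\in\mathcal K$. On $\A\setminus\A'$, it stays below $\log n$ at the integer times up to $n/2$. By the ballot estimate, this has probability $\ll n^{-1/2}\log n$. Moreover, $R_n$ lies in a fixed interval of length $O(\log n)$. Given the first half of the path, this also has probability $\ll n^{-1/2}\log n$. By \eqref{first}, the second part has $L^1$-norm $\ll n^{-1}(\log n)^2=o(n^{-1/2})$.

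For $\A\cap\A'$, we use \eqref{twopoint} both with $\eta\asymp d+\tau$ and with $\eta=\tau$. The integrand in \eqref{second} is
\[
\ll\min\{n^2(d+\tau)^{-2},\,n^{-2A'}\tau^{-2}\}\le n^{(3-A')/2}(d+\tau)^{-3/2}\tau^{-1/2}.
\]
So the third part has second moment $\ll n^{A+(3-A')/2}=n^{-2}$.
\end{proof}

\subsection{Removing the regularization}

Let $\Psi(t)=\sup_{x\in\T}|\Im X_N(t,x)|$. We need the following a priori bounds, which are proved in Section~\ref{sec:apriori}.

\begin{lemma}\label{le:apriori}
\begin{itemize}
\item[(i)] For $0<\epsilon\le1$, there is $b\in\{0,\pm\sqrt\epsilon\}$, depending only on $w$ and $\epsilon$, such that for all $t$ and all real $x$,
\[
h_N(t,x)\le h_N\big(t,x+(b+i\epsilon)/N\big)+C\sqrt\epsilon\,(1+\Psi(t)).
\]
\item[(ii)] W.o.p., $\Psi(t)\le K$ for all $|t|\le|t_0|$.
\item[(iii)] W.o.p., the function $(t,x)\mapsto h_N(t,x+iK^{-2}/N)$ has oscillation $O(1)$ on every square of side $K^{-8}/N$ contained in $\{|t|\le|t_0|\}$.
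\end{itemize}\end{lemma}

\begin{proof}[Proof of Theorems~\ref{th:sub} and~\ref{th:crit}]
Let $(\log N)^{C_0}\le T\le\sqrt N$, let $\tau,\epsilon$ be as in Proposition~\ref{pr:restart}, and put $\vartheta=T^{-1/80}$. We take $C_0$ so large that $K\sqrt\epsilon\le\vartheta\le1/\log N$ and that the errors in Propositions~\ref{pr:gauss} (with $y=T$) and~\ref{pr:restart} are at most $\vartheta$. The time $t$ stays in a fixed compact set. In the first three steps, $\gamma>0$ is arbitrary.

\smallskip\noindent\emph{Step 1: moving off the real axis.}
Let $Y=e^{\gamma h_N(t,x)}$ and $Y'=e^{\gamma h_N(t,x+(b+i\epsilon)/N)}$. By Lemma~\ref{le:apriori}, $(Y-Y')_+\ll\vartheta Y$ w.o.p. The exceptional event is negligible by \eqref{moments} and Cauchy--Schwarz. Since $\E Y'\le\E Y$,
\begin{equation}\label{step1}
\E|Y-Y'|\le2\,\E(Y-Y')_+\ll\vartheta\,m_N(\gamma).
\end{equation}

\noindent\emph{Step 2: factorization.}
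Let $h_N^0=\sqrt\beta\Re(wX_N^0)$ and $z_v=x+(v+i\epsilon)/N$. For a constant $B$, put
\[
Z_v=e^{\gamma h_N(t,z_v)},\qquad U_v=\min\big\{e^{\gamma h_N^0(t,z_v-\omega)},N^B\big\}.
\]
Let $Z(t,x)$ and $U(t,x)$ be their averages over $v\in[0,2\pi]$. By the two propositions, w.o.p.
\[
h_N(t,z_v)=G_\tau(t,x)+h^0_N(t,z_v-\omega)+O(\vartheta).
\]
On this event, distinguishing whether the truncation in $U_v$ is active, we get
\[
|Z_v-e^{\gamma G_\tau}U_v|\ll\vartheta Z_v+N^{-B}Z_v^2e^{-\gamma G_\tau}.
\]
By \eqref{moments} and Cauchy--Schwarz, the last term has mean at most $N^{-1}$ once $B$ is large enough. The exceptional event is again negligible, because $Z_v$ and $e^{\gamma G_\tau}U_v$ have polynomially bounded second moments. Hence
\begin{equation}\label{step2}
\E|Z-e^{\gamma G_\tau}U|\ll\vartheta\,m_N(\gamma).
\end{equation}

\noindent\emph{Step 3: the microscopic factor.}
The field $h_N^0(t,\cdot)$ is independent of $\F_{t-\tau}$. Its law is invariant under the rotation by $2\pi/N$, which amounts to a cyclic relabeling of the $B_j$. Since $U$ is an average over one full period,
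\[
\E[U\,|\,\F_{t-\tau}]=c_N(\gamma,B)
\]
is a deterministic constant, whatever the value of $\omega$. By Jensen's inequality, we also have $\E[U^2\,|\,\F_{t-\tau}]\le c_N(2\gamma,2B)$.

By \eqref{step1} and rotation invariance, $\E Z=(1+O(\vartheta))m_N(\gamma)$. So \eqref{step2} gives
\begin{equation}\label{step3}
c_N(\gamma,B)\,\E e^{\gamma G_\tau}=(1+O(\vartheta))\,m_N(\gamma).
\end{equation}
In particular, $c_N(\gamma,B)\asymp T^{\gamma^2/2}$. We take $B$ so large that this also holds for the pair $(2\gamma,2B)$. Then $V_\tau=U/c_N(\gamma,B)$ satisfies the assumptions of Theorem~\ref{th:general} with $\Lambda_\tau\ll T^{\gamma^2}$.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $f$ be Lipschitz with compact support. A translation of $x$ by $O(1/N)$ changes $f$ by $O(1/N)$. So \eqref{step1} shows that $\E|\mu_N^\gamma(f)-m_N(\gamma)^{-1}\int fZ|\ll\vartheta$. With \eqref{step2} and \eqref{step3}, this yields
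\begin{equation}\label{final}
\E\Big|\mu_N^\gamma(f)-\int fM_\tau V_\tau\Big|\ll\vartheta.
\end{equation}

If $\gamma<2$, take $T=N^\delta$ with $\delta>0$ so small that $\Lambda_\tau\le\tau^{-\kappa}$ for large $N$. Theorem~\ref{th:general}(a) then gives Theorem~\ref{th:sub}.

If $\gamma=2$, take $T=(\log N)^{C_0}$. Then $\log\tau^{-1}\sim\log N$ and $\vartheta\sqrt{\log N}\to0$. By Theorem~\ref{th:general}(b), $\sqrt{\log N}\,\mu_N^2(f)$ converges in law to $\nu^2(f)$ for every such $f$. This is Theorem~\ref{th:crit}.
\end{proof}

\subsection{The maximum}

\begin{proof}[Proof of Theorem~\ref{th:max}]
Let $H_N=\sup_{I\times J}h_N$ and let $f\ge0$ be a non-zero Lipschitz function supported in $I\times J$. For $0<\gamma'<\gamma<2$, by \eqref{moments},
\[
\mu_N^\gamma(f)\ll e^{(\gamma-\gamma')H_N}N^{-(\gamma^2-\gamma'^2)/2}\mu_N^{\gamma'}(f).
\]
The left side converges in law to $\nu^\gamma(f)$, which is almost surely positive by Lemma~\ref{le:ident}. The variable $\mu_N^{\gamma'}(f)$ has bounded mean. Hence $H_N\ge\frac{\gamma+\gamma'}{2}\log N-O_{\mathbb P}(1)$, and we let $\gamma'\to2$.

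For the upper bound, apply Lemma~\ref{le:apriori} with $\epsilon=K^{-2}$. W.o.p., $H_N$ exceeds by at most $O(1)$ the maximum of $h_N(t,x+iK^{-2}/N)$ over a fixed grid of $O(N^2K^{16})$ points. By \eqref{moments} with $\gamma=2$, each of these values exceeds $(2+\alpha)\log N$ with probability $O(N^{-2-2\alpha})$. A union bound proves the first claim.

Taking $J=\T$ and $w=\pm i$, we get $\sup_I\Psi/\log N\to2/\sqrt\beta$. The second claim now follows from \eqref{psi} below.
\end{proof}

\section{Asymptotic analysis}\label{sec:asymp}

We now use microscopic variables. Let $s=Nt$ and $x_j=N\theta_j$, and rescale the $B_j$ so that they are standard Brownian motions in the time $s$. Extend the labels to $\Z$ by $x_{j+N}=x_j+2\pi N$ and $B_{j+N}=B_j$, and write $x_{jk}=x_j-x_k$. With $\sigma^2=4/\beta$, equation \eqref{DBM} becomes
\begin{equation}\label{micro}
dx_j=\sigma\,dB_j+\sum_{k\in\Z\setminus\{j\}}\frac{2}{x_{jk}}\,ds.
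\end{equation}
Conditionally convergent sums over $\Z$ are always taken symmetrically. Let $X(s,z)=X_N(s/N,z/N)$, and let primes denote derivatives in $z$. Put
\[
q(z)=\frac{1}{2N}\Big(\cot\frac{z}{2N}+i\Big)=\frac{i}{2N}+\sum_{k\in\Z}\frac{1}{z-2\pi Nk}=-\frac iN\sum_{k\ge1}e^{ikz/N}.
\]
Then $X'(z)=\sum_{j=1}^Nq(z-x_j)=\frac i2+\sum_{j\in\Z}(z-x_j)^{-1}$.

Let $C_j=\cot\frac{z-x_j}{2N}$. The identity $(C_j-C_k)\cot\frac{x_{jk}}{2N}=C_jC_k+1$ shows that the drift in \eqref{micro} contributes
\[
-\frac1{2N^2}\sum_{1\le j<k\le N}(C_jC_k+1)=iX'-(X')^2-X''
\]
to $dX/ds$. By It\^o's formula, for $\Im z>0$,
\begin{equation}\label{SDE}
dX=\Big(iX'-(X')^2+\Big(\frac2\beta-1\Big)X''\Big)ds-\sigma\sum_{j=1}^Nq(z-x_j)\,dB_j.
\end{equation}
For $\Im z\ge1/N$, the coefficients of \eqref{SDE} and $X'$ are deterministically bounded by a power of $N$. So an estimate on $X$ which holds w.o.p.\ at each $(s,z)$, with an error at least $1/N$, holds w.o.p.\ simultaneously on any region of polynomial size. It suffices to take a union bound over a fine enough grid.

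\subsection{A priori estimates}\label{sec:apriori}

Let $\psi(\xi)=\Im X(\xi)$ for real $\xi$, taken to be right-continuous, and let $\bar x=N^{-1}\sum_{j=1}^Nx_j$. Since $\Im\log(1-e^{iv})=(v-\pi)/2$ for $0<v<2\pi$, we have
\[
\psi(\xi)=\tfrac12\,(\xi-2\pi j-\bar x+\pi N),\qquad x_j\le\xi<x_{j+1}.
\]
Thus $\psi$ has slope $1/2$ and only downward jumps, and
\begin{equation}\label{psi}
\Big|\max_j|x_j-2\pi j-\bar x+\pi N|-2\|\psi\|_\infty\Big|\le2\pi.
\end{equation}

We call a configuration \emph{rigid with center $c$} if $|x_j-2\pi j-c|\le10K$ for all $j$. In that case $\|\psi\|_\infty\ll K$. As $\Im X$ is the harmonic extension of $\psi$, it follows that for $\Im z>0$,
\begin{equation}\label{local}
|X'(z)|=\Big|\frac i2+\sum_{j\in\Z}\frac1{z-x_j}\Big|\ll\frac{K}{\Im z},\qquad |X''(z)|\ll\frac{K}{(\Im z)^2}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{le:apriori}]
(i) For $w=1$, take $b=0$ and use $|1-e^{iv-r}|^2\ge e^{-r}|1-e^{iv}|^2$ with $r=\epsilon/N$. Next, we have $\psi\ge\psi(\xi)-\sqrt\epsilon$ on $[\xi-2\sqrt\epsilon,\xi]$. The harmonic measure of this interval, seen from $\xi-\sqrt\epsilon+i\epsilon$, is $1-O(\sqrt\epsilon)$. This proves the claim for $w=-i$. The case $w=i$ is symmetric.

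(ii) Apply (i) with $w=\pm i$ and a small constant $\epsilon_0$. This gives $\|\psi\|_\infty\le2\sup_\xi|\Im X(\xi+i\epsilon_0)|+1$. By \eqref{moments}, $|\Im X(s,\xi+i\epsilon_0)|\le(\log N)^2$ w.o.p.\ at each point. The grid argument then shows that w.o.p.\ $\Psi(t)\ll(\log N)^2$ for all $|t|\le|t_0|$.

Before proving (iii), we record a consequence. The process $\bar x$ is a Brownian motion with variance $\sigma^2/N$ per unit time. Let $s_0=Nt_0$ and $c_0=\bar x(s_0)-\pi N$. By \eqref{psi}, w.o.p.
\begin{equation}\label{rigid}
|x_j(s)-2\pi j-c_0|\le K\qquad\text{for all }j\in\Z,\ |s|\le|s_0|.
\end{equation}

(iii) Let $\Im z=K^{-2}$. As long as the configuration is rigid, \eqref{local} shows that $|X'|\ll K^3$ and that the drift in \eqref{SDE} is $O(K^6)$. Moreover, $\sum_{j=1}^N|q(z-x_j)|^2\ll K^5$. Over a time interval of length $K^{-8}$, the drift thus contributes $O(K^{-2})$ and the martingale has quadratic variation $O(K^{-3})$. The claim follows from the Gaussian tail bound for continuous martingales and a union bound.
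\end{proof}

\subsection{Strong Gaussian approximation}

\begin{lemma}\label{le:linear}
Let $x$ solve \eqref{micro} on $[s_1,s]$ and let $c$ be measurable at time $s_1$. Suppose that w.o.p.\ $x$ is rigid with center $c$ on the whole interval. Let $\Im z\ge K^2$ and $z_r=z+i(s-r)$. Then, w.o.p.,
\[
X(s,z)=X(s_1,z_{s_1})-\sigma\int_{s_1}^s\sum_{j=1}^Nq(z_r-2\pi j-c)\,dB_j(r)+O_\prec\big((\Im z)^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
We stop the process when it ceases to be rigid. Along the path $z_r$, the term $iX'$ in \eqref{SDE} cancels. By \eqref{local}, the rest of the drift integrates to $O(K^2/\Im z)$. Furthermore,
\[
\sum_{j=1}^N|q(z_r-x_j)-q(z_r-2\pi j-c)|\ll K\sum_{j\in\Z}|z_r-2\pi j-c|^{-2}\ll\frac{K}{\Im z_r}.
\]
So replacing $x_j$ by $2\pi j+c$ in the stochastic integral produces a martingale with quadratic variation $O(K^2/\Im z)$. W.o.p., this martingale is $O_\prec((\Im z)^{-1/2})$.
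\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:gauss}]
For $1\le k<N/2$ and $s\ge s_0$, let
\[
dW_k=N^{-1/2}\sum_{j=1}^Ne^{-ik(2\pi j+c_0)/N}dB_j.
\]
These are independent standard complex Brownian motions, independent of $x(s_0)$. For $k\ge N/2$, and for times before $s_0$, we use auxiliary independent Brownian motions. Define
\[
g_k(s/N)=i\sqrt{2k/N}\int_{-\infty}^se^{-k(s-r)/N}dW_k(r).
\]
These processes have the required law. For $t\ge t_0$, let $\F_t$ be generated by $x(s_0)$ and by the increments of all the Brownian motions up to time $Nt$.

By \eqref{rigid}, Lemma~\ref{le:linear} applies with $s_1=s_0$ and $c=c_0$. Let $y=\Im z$. Since $s-s_0\ge N(\log N)^2/2$, the term $X(s_0,z_{s_0})$ is $O(Ne^{-(\log N)^2/2})$. We expand $q$ in its Fourier series and use $\sqrt\beta\,\sigma=2$. After multiplication by $\sqrt\beta$, the stochastic term in the lemma becomes
\[
\frac{2i}{\sqrt N}\sum_{k<N/2}e^{ikz/N}\int_{s_0}^se^{-k(s-r)/N}dW_k(r),
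\]
plus the contribution of the modes $k\ge N/2$, whose conditional variance given $x(s_0)$ is $O(Ne^{-y})$. The displayed sum differs from $\Xi(s/N,z/N)$ by a Gaussian variable of variance $O(e^{-y}+e^{-(\log N)^2})$. As $K^2\le y\le N$, all these errors are w.o.p.\ smaller than $y^{-1/2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:restart}}

We translate time and space so that $t-\tau$ corresponds to $s=0$ and the point under consideration is the origin. By \eqref{rigid}, after an $\F_{t_0}$-measurable cyclic relabeling, w.o.p.\ $|x_j(s)-2\pi j|\le K+\pi$ for all $j$ and $s\in[0,T]$. For $\Im z\ge1$, let
\[
p_j(z)=\frac{2\Im z}{|z-2\pi j|^2},\qquad\text{so that}\qquad\sum_{j\in\Z}p_j(z)=1+O(e^{-\Im z}).
\]
Let $\omega'$ be the mean of $x_j(0)-2\pi j$ for the weights $p_j(iT)$. Let $y$ be the solution of \eqref{micro} with $y_j(0)=2\pi j+\omega'$ and the same noise as $x$. Up to labels, $y$ is the process which defines $X_N^0$, rotated by an $\F_{t-\tau}$-measurable angle. This angle is our $\omega$.

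Write $X^x,X^y$ for the two fields and $\Delta=X^x-X^y$. Since $X^y(0,z)=\log(1-e^{i(z-\omega')})$ is $O(e^{-T})$ at $z=iT$, we have to show that w.o.p.
\begin{equation}\label{goal}
\Delta(T,v+i\epsilon)=\Delta(0,iT)+O_\prec(T^{-1/32})\qquad\text{for all }0\le v\le2\pi.
\end{equation}

Let $u_j=x_j-y_j$ and $m_j=(x_j+y_j)/2$, with differences $u_{jk}$ and $m_{jk}$. At almost every time,
\begin{equation}\label{um}
\frac{du_j}{ds}=\sum_{k\ne j}c_{jk}(u_k-u_j),\qquad dm_j=\sigma\,dB_j+\sum_{k\ne j}c_{jk}m_{jk}\,ds,\qquad c_{jk}=\frac{2}{x_{jk}y_{jk}}>0.
\end{equation}
The sequence $u$ is $N$-periodic and absolutely continuous in time. By \eqref{um}, $\max_j|u_j|$ does not increase, and the mean $\bar u$ of $u$ over a period is constant. In particular, w.o.p.\ the configurations $x$, $y$ and $m$ are rigid with center $0$ on $[0,T]$. All the computations below are carried out up to the first time at which this fails. Rigidity gives
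\begin{equation}\label{lower}
|u_j|\ll K,\qquad c_{jk}\gg\big((j-k)^2+K^2\big)^{-1}.
\end{equation}
We will not need any upper bound on $c_{jk}$ for nearby particles. We use the scales
\[
\eta=K^2\le\ell_0=T^{1/8}\le\ell=T^{1/4}\le L=T^{1/2}.
\]

\smallskip\noindent\emph{Step 1: local averages of $u$.}
We apply Lemma~\ref{le:linear} to $x$ and to $y$ with $c=0$. The stochastic integrals coincide. Hence, w.o.p., simultaneously for $s\in[0,T]$ and $K^2\le\Im z\le T$,
\begin{equation}\label{transport}
\Delta(s,z)=\Delta(0,z+is)+O_\prec\big((\Im z)^{-1/2}\big).
\end{equation}
On the other hand, by the partial fraction expansion of $q$,
\begin{equation}\label{Delta}
\Delta(s,z)=-\frac i2\,\bar u-\sum_{j\in\Z}\int_{y_j}^{x_j}\frac{dr}{z-r}.
\end{equation}
Let $P(s,z)=\sum_jp_j(z)u_j(s)$. Taking imaginary parts in \eqref{Delta}, we find $2\Im\Delta=P-\bar u+O(K^2/\Im z)$ for $\Im z\ge K^2$. So \eqref{transport} also holds with $P$ in place of $\Delta$.

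The function $P(0,\cdot)$ is harmonic, is $O(K)$ for $\Im z\ge1$, and vanishes at $iT$ by the choice of $\omega'$. Therefore $|P(0,z)|\ll K\min\{1,|z-iT|/T\}$ for $\Im z\ge T/2$. Let $\hat u_j$ be the mean of $(u_k)_k$ for the weights $p_k(2\pi j+i\ell)$. We conclude that w.o.p.
\begin{equation}\label{averages}
\hat u_j(s)\prec\ell^{-1/2}+\min\{1,(|j|+L)/T\}\qquad\text{for all }j\in\Z,\ s\in[T-L,T].
\end{equation}

\smallskip\noindent\emph{Step 2: a weighted energy estimate.}
Let $Y=\eta+T-s$ and $\zeta=iY$, and define
\[
\chi(s,r)=\Im\frac{1}{r-\zeta}=\frac{Y}{r^2+Y^2},\qquad
S=\sum_{j\in\Z}\chi_ju_j^2,\qquad
\mathcal D=\sum_{j\in\Z}\chi_j\sum_{k\ne j}c_{jk}u_{jk}^2.
\]
Here $\chi_j=\chi(s,m_j)$, and we use the same notation for the derivatives of $\chi$. By periodicity, $S$ is a smooth function of finitely many semimartingales. We have $\chi_j\asymp Y/(j^2+Y^2)$, $|\chi_j'|\le\chi_j/Y$ and $|\chi_j''|\le2\chi_j/Y^2$.

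By \eqref{um}, the derivative of $u_j^2$ is $\sum_kc_{jk}(u_k^2-u_j^2-u_{jk}^2)$. It\^o's formula and the symmetry of $c_{jk}$ give
\begin{equation}\label{dS}
dS=\sum_ju_j^2\Big(\partial_s\chi_j+\frac{\sigma^2}{2}\chi_j''+\sum_{k\ne j}c_{jk}\big(\chi_k-\chi_j+\chi_j'm_{jk}\big)\Big)ds-\mathcal D\,ds+d\mathcal M,
\end{equation}
where $d\mathcal M=\sigma\sum_j\chi_j'u_j^2\,dB_j$. The rearrangement of the sums is justified at every time without collision, hence at almost every time.

Two exact identities control the inner sum. The first is
\[
\chi_k-\chi_j+\chi_j'm_{jk}=m_{jk}^2\,\rho_{jk},\qquad \rho_{jk}=\Im\frac{1}{(m_j-\zeta)^2(m_k-\zeta)},\qquad|\rho_{jk}|\le\frac{\chi_j}{Y^2}.
\]
The second follows from $x_{jk}y_{jk}=m_{jk}^2-u_{jk}^2/4$ and reads
\[
c_{jk}m_{jk}^2=2+\tfrac14\,c_{jk}u_{jk}^2.
\]
Thus the inner sum in \eqref{dS} equals
\[
2\sum_{k\ne j}\rho_{jk}+\frac14\sum_{k\ne j}c_{jk}u_{jk}^2\,\rho_{jk}.
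\]
Since $u_j^2|\rho_{jk}|\ll K^2\chi_j/\eta^2=o(\chi_j)$, the second term contributes at most $\mathcal D/2$ to the drift of $S$ for large $N$. For the first term, \eqref{local} applied to the configuration $m$ gives $\sum_k(m_k-\zeta)^{-1}=i/2+O(K/Y)$. Hence
\[
2\sum_{k\ne j}\rho_{jk}=\Im\frac{i}{(m_j-\zeta)^2}+O\Big(\frac{K\chi_j}{Y^2}\Big)=-\partial_s\chi_j+O\Big(\frac{K\chi_j}{Y^2}\Big).
\]
We have shown that
\[
dS\le\frac{CK}{Y^2}\,S\,ds-\frac12\mathcal D\,ds+d\mathcal M,\qquad d\langle\mathcal M\rangle\ll\frac{S^2}{Y^2}\,ds.
\]

Let $\mathcal E$ be the stochastic exponential of $\int_0^s(CKY^{-2}ds+S^{-1}d\mathcal M)$, with $S^{-1}d\mathcal M=0$ where $S=0$. Then $d(S/\mathcal E)\le-\frac12(\mathcal D/\mathcal E)\,ds$. Since $\int_0^TY^{-2}ds\le K^{-2}$, w.o.p.\ $\frac12\le\mathcal E\le2$ on $[0,T]$. On this event,
\begin{equation}\label{energy}
S(T)\le4S(s)\quad\text{for all }s\le T,\qquad\int_0^T\mathcal D\,ds\le4S(0)\ll K^2.
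\end{equation}

\smallskip\noindent\emph{Step 3: the energy is small at the final time.}
By Jensen's inequality and \eqref{lower},
\[
(u_j-\hat u_j)^2\ll\sum_k\frac{\ell\,u_{jk}^2}{(j-k)^2+\ell^2}\ll\ell\sum_{k\ne j}c_{jk}u_{jk}^2.
\]
For $s\in[T-L,T]$ we have $Y\le2L$, so \eqref{averages} gives $\sum_j\chi_j\hat u_j^2\prec\ell^{-1}+L/T$. Therefore
\[
S(s)\prec\ell\,\mathcal D(s)+\ell^{-1}+L/T.
\]
We average this over $s\in[T-L,T]$ and use \eqref{energy}. W.o.p.,
\begin{equation}\label{small}
\sum_{j\in\Z}\frac{\eta\,u_j(T)^2}{j^2+\eta^2}\asymp S(T)\prec\frac{\ell}{L}+\frac1\ell+\frac LT\ll T^{-1/4}.
\end{equation}

\smallskip\noindent\emph{Step 4: comparison of the fields.}
Let $z=v+i\epsilon$ with $0\le v\le2\pi$. For $r$ between $y_j$ and $x_j$, rigidity gives
\[
|z-r|\gg\frac{\epsilon}{\eta}(|j|+\eta),\qquad|i\ell_0-r|\gg|j|+\ell_0.
\]
By \eqref{Delta}, Cauchy--Schwarz and \eqref{small},
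\[
|\Delta(T,z)-\Delta(T,i\ell_0)|\ll\frac\eta\epsilon\sum_{j\in\Z}\frac{|u_j(T)|}{|j|+\eta}\cdot\frac{\ell_0}{|j|+\ell_0}\prec\frac{\sqrt{S(T)\,\ell_0}}{\epsilon}\prec T^{-1/32}.
\]
Finally, \eqref{transport} and \eqref{local} give
\[
\Delta(T,i\ell_0)=\Delta(0,iT+i\ell_0)+O_\prec(\ell_0^{-1/2})=\Delta(0,iT)+O_\prec(T^{-1/16}).
\]
This proves \eqref{goal}, and with it Proposition~\ref{pr:restart}. \qed

\appendix
\section{The Gaussian multiplicative chaos of $G$}\label{app}

Let $G^{(k)}$ be the sum of the first $k$ modes of $G$, and let
\[
\nu_k^\gamma=\exp\Big(\gamma G^{(k)}-\frac{\gamma^2}{2}\E (G^{(k)})^2\Big)\,dt\,dx.
\]
These measures form a martingale, and for $\gamma<2$ we denote their almost sure limit by $\nu^\gamma$ \cite{Kah}. Regularization by convolution leads to the same measure \cite{Ber,Sha}.

\begin{lemma}\label{le:ident}
Let $f$ be continuous with compact support. If $\int fM_\tau$ converges in $L^1(\mathbb P)$ as $\tau\to0$, then its limit is $\nu^\gamma(f)$. If in addition $f\ge0$ and $f\not\equiv0$, then $\nu^\gamma(f)>0$ almost surely.
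\end{lemma}

\begin{proof}
Call the limit $\mathcal L$. The conditional expectation of $\int fM_\tau$ given $g_1,\dots,g_k$ is the same integral formed with $G^{(k)}$, and it converges to $\nu_k^\gamma(f)$ in $L^1(\mathbb P)$ as $\tau\to0$. So $\E[\mathcal L\,|\,g_1,\dots,g_k]=\nu_k^\gamma(f)$, and $\mathcal L=\nu^\gamma(f)$ by martingale convergence.

In particular, $\E\nu^\gamma(f)=\int f$. Removing finitely many modes multiplies the measure by a positive continuous density. Hence, for $f\ge0$, $\{\nu^\gamma(f)>0\}$ is a tail event. It has positive probability, and Kolmogorov's zero-one law concludes the proof.
\end{proof}

In the critical case, we rely on two published results.

\begin{itemize}
\item[(A)] (\cite{DRSV,JSW,Lac}.) Let $\Phi$ be a centered Gaussian field on a planar domain whose covariance is $-\log|p-q|$ plus a smooth function. Let $\Phi_\tau$ be its convolution, at scale $\tau$, with a smooth compactly supported mollifier. Then $\sqrt{\log\tau^{-1}}\exp(2\Phi_\tau-2\E\Phi_\tau^2)\,dp$ converges vaguely in probability to a non-trivial measure which almost surely has no atoms.
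\item[(B)] (\cite[Theorem 1.1]{JS}.) Let $\Phi_k,\tilde\Phi_k$ be centered Gaussian fields with H\"older continuous covariances on a compact doubling metric space, and let $\lambda_k$ be deterministic positive Radon measures. Suppose that the difference of the two covariances is bounded uniformly in $k$, and tends to zero uniformly outside every neighborhood of the diagonal. If $\exp(\tilde\Phi_k-\frac12\E\tilde\Phi_k^2)\,d\lambda_k$ converges in law to an almost surely non-atomic measure, then $\exp(\Phi_k-\frac12\E\Phi_k^2)\,d\lambda_k$ converges in law to the same measure.
\end{itemize}

The kernel \eqref{cov} equals
\[
-\log\Big|2\sinh\frac{t-t'+i(x-x')}{2}\Big|+\frac{|t-t'|}{2}.
\]
Add to $G$ an independent Brownian motion in the variable $t$, started before the time interval of interest. This cancels the non-smooth term $|t-t'|/2$, so (A) applies to the sum in each chart of the cylinder. The added field is continuous, so it only multiplies the measure by a positive continuous density. Hence the conclusion of (A) holds for $G$ itself, and we denote the limit by $\nu^2$.

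\begin{lemma}\label{le:crit}
For $\gamma=2$, the measure $\sqrt{\log\tau^{-1}}\,M_\tau\,dt\,dx$ converges in law to $\nu^2$ as $\tau\to0$.
\end{lemma}

\begin{proof}
The covariance of $G_\tau$ is $-\log|1-e^{-|t-t'|-2\tau+i(x-x')}|$. On compact sets, both this kernel and that of the mollified field equal $-\log(|t-t'|+d+\tau)+O(1)$. Both converge to \eqref{cov} uniformly away from the diagonal. We apply (B) along any sequence $\tau\to0$, on $[-R,R]\times\T$, with the reference measures $\sqrt{\log\tau^{-1}}\,\phi(t)\,dt\,dx$, where $\phi\ge0$ is continuous and supported in $(-R,R)$.
\end{proof}

\end{document}
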